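# Computing Multidimensional Residues of Arbitrary Systems

Claude

*Autonomous unpublished manuscript*

## Abstract

Cattani, Dickenstein and Sturmfels wrote the global residue of $n$ polynomials in $n$ variables as one integral attached to their weighted initial forms, assuming that these forms vanish together only at the origin. We remove this hypothesis, and we also allow infinitely many zeros.

Their integral, taken for a deformation of the system and with a linear factor added to its denominator, is a rational function of two parameters. The residues at the isolated zeros, and their sum, can be read off from its Laurent coefficients. Roots that escape to infinity contribute only a polynomial. Roots that converge to a component of positive dimension are recognized by a converse to the principle of continuity for residues. The result holds over every field.

Deforming to pure powers gives a closed formula with a fixed number of nested sums and products. Hence global residues can be computed, and membership in complete intersection ideals can be decided, within the counting hierarchy. The best bound known before was polynomial space. With one more equation, membership becomes PSPACE-hard. So is the computation of normal forms modulo a complete intersection.

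## 0. Residues and Bezoutians

The global residue is the dualizing functional of a zero-dimensional complete intersection. It decides ideal membership [13], and it yields traces, normal forms and degrees of maps [9]. Cattani, Dickenstein and Sturmfels [9] evaluated it by a series expansion when the system is a flat deformation of its initial forms. Later formulas [8],[10],[11],[17],[26] replace weighted projective space by a toric variety, and they too exclude zeros at infinity. For a general system with finitely many zeros, the standard methods eliminate variables and then apply the transformation law [13],[15],[16],[25]. We give a series formula that needs no hypothesis on the system.

The deformation we use is classical. It underlies Canny's generalized characteristic polynomial [7]. It also underlies a limiting process of Aizenberg, which Perotti [21] applied to logarithmic residues and, through them, to sums of local residues. Elkadi and Yger [16] compute global residues by combining a perturbation with the generalized transformation law. When the system has components of positive dimension, perturbed roots can converge to spurious points on them, and such points may persist under every perturbation [23]. Andrews, Garg, Oliveira and Schost [3] discard these points by computing Chow forms in all higher dimensions. Here they are detected by a pole of the residue itself.

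The plan is as follows. In §1 we prove the converse (1.7) to the principle of continuity and the main theorem (1.8). In §2 we specialize to pure powers and obtain a finite formula. Its complexity is bounded in §3. In §4 we apply it to ideal membership and show that the restriction to $n$ equations matters. An example is worked out in §5. The rest of this section recalls the facts that we need.

Let $K$ be a field, let $g_1,\dots,g_n\in K[x]=K[x_1,\dots,x_n]$ generate the ideal $I$, and let $Z(g)\subset\bar K^n$ be their zero set. Using divided differences, write
$$g_i(x)-g_i(y)=\sum_j g_{ij}(x,y)(x_j-y_j),$$
and put $\Delta_g=\det(g_{ij})$. By Cramer's rule, every polynomial $H$ satisfies
$$\bigl(H(x)-H(y)\bigr)\,\Delta_g(x,y)\ \in\ \langle g(x),g(y)\rangle. \tag{0.1}$$

**(0.2) Duality** (Scheja and Storch [24, §3]). *Let $A$ be a direct factor of $K[x]/I$ of finite dimension over $K$. The map $A^*\to A$ that applies a functional to the variables $y$ in $\Delta_g$ is an isomorphism of $A$-modules.*

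The preimage $\rho$ of $1$ is the *residue* on $A$. This construction commutes with field extensions. By (0.1) it also commutes with decompositions of $A$ into factors, so (0.2) is a statement about the local algebras at isolated zeros. The pairing $(H,H')\mapsto\rho(HH')$ is nondegenerate. The trace of multiplication by $H$ is $\rho(HJ)$, where $J$ is the Jacobian [24, (4.2)].

For an isolated zero $p$, let $\mathrm{Res}_{g,p}$ be the residue on the local algebra at $p$. We define
$$\mathrm{Res}_g(h)=\sum_{p\ \text{isolated}}\mathrm{Res}_{g,p}(h).$$
If $K\subset\mathbb C$ and $Z(g)$ is finite, this is the usual global residue of $h\,dx/g_1\cdots g_n$ [9, §0].

Fix positive integer weights $w$. Let $G_1,\dots,G_n$ have initial forms $P_i$ of weighted degrees $d_i$. We call $G$ *flat* if the $P_i$ have no common zero other than the origin. In that case $Z(G)$ is finite. Define $B_j(x)$ by
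$$\prod_i \bigl(t^{d_i}G_i(t^{-w_1}x_1,\dots,t^{-w_n}x_n)\bigr)^{-1}=\sum_{j\ge0}B_j(x)\,t^j .$$

**(0.3) Theorem** ([9, (1.14), (1.17), (1.18)]). *Let $G$ be flat with complex coefficients, and let $T=\{x:|P_i(x)|=r^{d_i}\text{ for all } i\}$ with $r$ large. Put $s(a)=\langle w,a\rangle+\sum w_i-\sum d_i$. Then*
$$\mathrm{Res}_G(x^a)=\frac1{(2\pi i)^n}\int_T\frac{x^a\,dx}{G_1\cdots G_n}=\frac1{(2\pi i)^n}\int_T x^aB_{s(a)}(x)\,dx ,$$
*and the residue vanishes if $s(a)<0$.*

## 1. Deformations of an Arbitrary System

In this section $g$ is arbitrary. Choose $f_1,\dots,f_n\in K[x]$ such that $G=g+\tau f$ is flat over $K(\tau)$ for some weights. If $g$ is flat, we may take $f=0$. In every case we may take
$$f_i=x_i^d+c_i,\qquad d>\max_j\deg g_j, \tag{1.1}$$
where the $c_i$ are new indeterminates adjoined to $K$. The zeros of (1.1) have algebraically independent coordinates over the original field. So this $f$ has no zero in common with $g$, unless all the $g_i$ vanish identically.

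Let $u_1,\dots,u_n,v$ be further indeterminates, and put $\ell=\sum u_ix_i$. For $H$ regular at the roots of $G$, consider the rational function
$$\Phi_H(\tau,\zeta)=\mathrm{Res}_G\Bigl(\frac{H}{\zeta-\ell}\Bigr)=\sum_k\phi_{H,k}(\zeta)\,\tau^k , \tag{1.2}$$
where the right side is its Laurent expansion at $\tau=0$. For a polynomial $h$, complex data, generic $\tau$ and large $|\zeta|$, we can apply (0.3) to each term of a geometric series. This gives
$$\Phi_h(\tau,\zeta)=\frac1{(2\pi i)^n}\int_T\frac{h\,dx}{(\zeta-\ell)\,G_1\cdots G_n}. \tag{1.3}$$
So $\Phi_h$ is the rational continuation of a single integral over the cycle defined by the initial forms.

We write $[\tau^k]$ for the coefficient of $\tau^k$. For a rational function $\phi(\zeta)$, we write $\operatorname{Tres}\phi$ for the sum of its residues at all finite poles. This equals the coefficient of $\zeta^{-1}$ in its expansion at infinity.

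Let $\Bbbk$ be an algebraic closure of $K(u,v)$, and set
$$O=\Bbbk[[\tau]],\qquad F=\Bbbk((\tau)),\qquad V=F[x]/\langle G\rangle .$$
The residue field of a local factor of $V$ is finite over $F$, so the $\tau$-adic valuation extends uniquely to it. The images of the $x_i$ in this field form a root $\xi$ of $G$. An element of nonnegative valuation is called *bounded*, and its reduction in $\Bbbk$ is its *limit*.

The coordinates of $\xi$ are algebraic over $K(\tau)$. If they are all bounded, their limit is a point $p\in Z(g)$, which we call a *limit point*. The $u_i$ are algebraically independent over $\bar K$. Hence $\ell$ takes distinct values at distinct limit points. For the same reason the leading terms in $\ell(\xi)$ cannot cancel, so $\ell(\xi)$ is unbounded whenever $\xi$ is.

**(1.4) Lemma.** *Let $V'$ be a local factor of $V$, with root $\xi$ and residue $\rho'$. For $H,L\in V'$, put $\phi_k(\zeta)=[\tau^k]\,\rho'\bigl(H/(\zeta-L)\bigr)$.*

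*(i) If $L(\xi)$ is unbounded, then $\phi_k$ is a polynomial in $\zeta$.*

*(ii) If $L(\xi)$ has limit $a$, then $\phi_k$ is the finite sum*
$$\phi_k=\sum_{m\ge0}\frac{[\tau^k]\,\rho'\bigl(H(L-a)^m\bigr)}{(\zeta-a)^{m+1}} .$$

**Proof:** Put $M=L^{-1}$ in case (i) and $M=L-a$ in case (ii). The eigenvalues of multiplication by $M$ are the conjugates of $M(\xi)$, so they have positive valuation. The characteristic polynomial therefore has coefficients in $O$ and is a pure power modulo $\tau$. By Cayley–Hamilton, $O[M]$ is a finite $O$-module and some power of $M$ lies in $\tau O[M]$. Hence $M^m\to0$ in the $\tau$-adic topology.

It follows that $1/(\zeta-L)$ equals $-\sum_m\zeta^mM^{m+1}$ in case (i), and $\sum_m M^m/(\zeta-a)^{m+1}$ in case (ii). Multiply by $H$ and apply $\rho'$. Only finitely many terms contribute to each power of $\tau$. $\diamond$

Group the local factors as $V=V_\infty\times\prod_pV_p$. Here $V_\infty$ collects the unbounded roots, and $V_p$ collects those with limit $p$. Let $\rho_p$ be the residue on $V_p$, and let $R_p$ be the image of $O[x]$ in $V_p$.

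As in the last proof, each $x_i-p_i$ is integral over $O$ and has a power in $\tau R_p$. Thus $R_p$ is a local ring, finite and free over $O$. Every rational function $H\in\Bbbk(x)$ that is regular at $p$ has an image in $R_p$, and we write
$$\rho_p(H)=\sum_k\lambda_{p,k}(H)\,\tau^k . \tag{1.5}$$
Since $\rho_p(R_p)$ is a finite $O$-module, the functionals $\lambda_{p,k}$ vanish for $k\ll0$. Each of them annihilates a power of the maximal ideal $\mathfrak m_p$.

Suppose $H\in\Bbbk(x)$ is regular at all roots and limit points. Lemma (1.4) with $L=\ell$ gives the partial fraction decomposition
$$\phi_{H,k}(\zeta)=\text{polynomial}+\sum_p\sum_{m\ge0}\frac{\lambda_{p,k}\bigl(H\,(\ell-\ell(p))^m\bigr)}{(\zeta-\ell(p))^{m+1}} . \tag{1.6}$$

Part (i) of the next statement is the familiar principle of continuity. Part (ii) is its converse.

**(1.7) Proposition.** *(i) Every isolated zero $p$ of $g$ is a limit point, and $\dim V_p$ is its multiplicity. Moreover $\lambda_{p,k}=0$ for $k<0$, and $\lambda_{p,0}=\mathrm{Res}_{g,p}$.*

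*(ii) If a limit point $p$ is not isolated in $Z(g)$, then $\lambda_{p,k}\ne0$ for some $k<0$. If also $f(p)\neq0$, then $\lambda_{p,-1}\ne0$.*

**Proof:** (i) The ring $O$ is henselian, and $p$ is an isolated point in the special fiber of $O[x]/\langle G\rangle$. Hence this algebra has a local direct factor $R$, finite over $O$, such that $R/\tau R$ is the local algebra of $g$ at $p$ [27, Tag 04GG]. The elements $G_1,\dots,G_n,\tau$ form a system of parameters in the regular local ring of $O[x]$ at $(\tau,p)$. They are therefore a regular sequence, and $R$ is free over $O$.

The roots belonging to $R[1/\tau]$ are bounded and have limit $p$. Conversely, the idempotent defining $R$ takes the value $1$ at each root with limit $p$. So $R[1/\tau]=V_p$ and $R=R_p$.

The Bezoutian $\Delta_G$ defines a map $\mathrm{Hom}_O(R,O)\to R$ between free modules of equal rank. Modulo $\tau$ it is the isomorphism (0.2) for $g$ at $p$, so it is bijective. The preimage of $1$ is $\rho_p$. Hence $\rho_p(R)\subset O$, and $\rho_p$ reduces to $\mathrm{Res}_{g,p}$.

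(ii) Since $\rho_p(G_iH)=0$, we have
$$\lambda_{p,k}(g_iH)=-\lambda_{p,k-1}(f_iH)\qquad\text{for all } i,\ k,\ H. \tag{$*$}$$
Suppose that $\lambda_{p,k}=0$ for all $k<0$. Then $\rho_p(R_p)\subset O$, so
$$E(x)=\rho_p\bigl(\Delta_G(x,\cdot)\bigr)$$
lies in $O[x]$. Its reduction modulo $\tau$ is $E_0(x)=\lambda_{p,0}(\Delta_g(x,\cdot))$. By the definition of the residue, $E$ maps to $1$ in $V_p$. Evaluating at a root with limit $p$ and reducing, we get $E_0(p)=1$.

By $(*)$, the functional $\lambda_{p,0}$ annihilates $I$. It also annihilates $\mathfrak m_p^m$ for some $m$. Take $H\in\mathfrak m_p^m$ and apply $\lambda_{p,0}$ to the variables $y$ in (0.1). The result is $H E_0\in I$. Since $E_0(p)\ne0$, the ideal $I$ contains $\mathfrak m_p^m$ locally at $p$. So $p$ is isolated, and this proves the first claim.

Finally, let $f_i(p)\ne0$. Then $f_i$ is a unit at $p$, and $(*)$ shows that $\lambda_{p,k}=0$ implies $\lambda_{p,k-1}=0$. The second claim follows. $\diamond$

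We can now state the main result. Put
$$\eta=\prod_i(1-u_ix_i)^{-1},\qquad \psi(\zeta)=\phi_{\eta,-1}(\zeta).$$
The function $\eta$ is regular at all roots and limit points. In characteristic zero one may take $\eta=1$ instead.

**(1.8) Theorem.** *Let $g_1,\dots,g_n,h$ be any polynomials in $n$ variables over any field.*

*(i) At each isolated zero $p$ we have $\mathrm{Res}_{g,p}(h)=\operatorname{res}_{\zeta=\ell(p)}\phi_{h,0}$.*

*(ii) If $Z(g)$ is finite, then $\mathrm{Res}_g(h)=\operatorname{Tres}\phi_{h,0}$.*

*(iii) Let $Z(g)$ be arbitrary, and choose $f$ with no zero in common with $g$. Then*
$$\mathrm{Res}_g(h)=\sum_{a\in\Bbbk,\ \psi\text{ regular at }a}\ \operatorname{res}_{\zeta=a}\phi_{h,0}.$$

The case excluded from (iii), where all the $g_i$ vanish identically, has no isolated zeros. Before the proof we record two consequences. The first turns the selection of poles in (iii) into a second application of the same formula.

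**(1.9) Corollary.** *Suppose that $f$ and $g$ have no common zero. Then $L=\psi(\ell)+v\ell$ is regular at the roots of $G$, and*
$$\mathrm{Res}_g(h)=\operatorname{Tres}\ [\tau^0]\ \mathrm{Res}_G\Bigl(\frac h{\zeta-L}\Bigr).$$

The second extends the weighted Euler–Jacobi theorem [9, (1.18)]. For unit weights it is closely related to a result of Płoski [22].

**(1.10) Corollary.** *Let $K\subset\mathbb C$, let $Z(g)$ be finite, and let $\delta=\dim V_\infty$ be the number of roots lost at infinity. If $d_i$ is the weighted degree of $G_i$, then*
$$\mathrm{Res}_g(h)=0\quad\text{whenever}\quad \deg_w h<\sum d_i-\sum w_i-\delta\max w_i .$$

**Proof of (1.8):** By (1.6), the finite poles of $\phi_{h,0}$ are among the values $\ell(p)$ at the limit points. The residue at $\ell(p)$ is $\lambda_{p,0}(h)$. Together with (1.7)(i) this proves (i). If $Z(g)$ is finite, every limit point is isolated, and (ii) follows.

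For (iii), fix a limit point $p$ and put $\lambda=\lambda_{p,-1}$. By (1.7), the point $p$ is isolated if and only if $\lambda=0$. So it suffices to show that $\psi$ has a pole at $\ell(p)$ exactly when $\lambda\neq0$. If $\lambda=0$, there is no pole, by (1.6).

Suppose that $\lambda\ne0$. The numbers $\lambda_a=\lambda((x-p)^a)$ are not all zero, and only finitely many are nonzero. They lie in $\bar K$, because $V_p$ and $\rho_p$ can already be constructed over $\bar K((\tau))$. Expanding $\eta$ at $p$, we find that the residue of $\psi$ at $\ell(p)$ is
$$\lambda(\eta)=\prod_i\frac1{1-u_ip_i}\ \sum_a\lambda_a\prod_i\Bigl(\frac{u_i}{1-u_ip_i}\Bigr)^{a_i}.$$
This is nonzero, since the elements $u_i/(1-u_ip_i)$ are algebraically independent over $\bar K$.

If $\eta=1$, the principal part of $\psi$ at $\ell(p)$ has the coefficients $\sum_{|a|=m}\binom ma\lambda_au^a$. In characteristic zero these are not all zero. $\diamond$

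**Proof of (1.9):** Let $\xi$ be a root of $G$ and $p$ a limit point. If $\ell(\xi)=\ell(p)$, then $\xi=p$, because the $u_i$ are independent over the algebraic closure of $K(\tau)$. This would give $\tau f(p)=G(p)=0$, contrary to the hypothesis. Hence $\ell(\xi)\neq\ell(p)$, and $L$ is regular at every root.

By the preceding proof, the finite poles of $\psi(\zeta)+v\zeta$ are exactly the values $\ell(p)$ at the non-isolated limit points. There is also a pole at infinity, because $v$ does not occur in $\psi$. Thus $L(\xi)$ is bounded if and only if $\xi$ converges to an isolated zero. By (1.4), the right side of the formula equals $\sum_{p\text{ isolated}}\lambda_{p,0}(h)$. Now apply (1.7)(i). $\diamond$

**Proof of (1.10):** Let $\chi(z)$ be the determinant of multiplication by $1-z\ell^{-1}$ on $V_\infty$. It has degree $\delta$ and lies in $1+\tau O[z]$. By Cayley–Hamilton, $\chi(\ell)=0$ in $V_\infty$. Therefore
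$$\sum_p\rho_p\bigl(h\,\chi(\ell)\bigr)=\mathrm{Res}_G\bigl(h\,\chi(\ell)\bigr).$$
The right side vanishes by (0.3). By (1.7)(i), the left side reduces to $\mathrm{Res}_g(h)$ modulo $\tau$. $\diamond$

**(1.11) Remarks.**

(i) If $g$ is flat and $f=0$, then $\Phi_h$ does not depend on $\tau$. In this case (1.8)(ii) and (1.3) give back the integral in (0.3).

(ii) The order of the two expansions matters. If $\Phi_h$ is expanded in $1/\zeta$ first, the coefficient of $\zeta^{-1}$ is $\mathrm{Res}_G(h)$, which includes the escaping roots.

(iii) Formula (0.3) is polynomial in the coefficients of the lower order terms. No such formula can hold in general. The system $(x_1,\ x_1x_2+cx_2-1)$ has initial forms $x_1$ and $x_1x_2$ for all weights. Its residue at $h=1$ is $1/c$ for $c\ne0$, and $0$ for $c=0$.

(iv) The bound in (1.10) is attained. Take unit weights, $g=(x_1,\ x_1x_2^{d-1}+x_2^{d-\delta})$ and $f=(0,x_2^d)$, with $1\le\delta<d$. Then $\mathrm{Res}_g(x_2^{d-\delta-1})=1$.

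## 2. Deformation to Pure Powers

We now take $f$ as in (1.1), and we put
$$\theta=1/\tau,\qquad q_i=c_i+\theta g_i,\qquad N=d^n .$$
The polynomials $\theta G_i=x_i^d+q_i$ form a Gröbner basis, and $\dim V=N$. Let $J$ be their Jacobian, and let $\langle H\rangle$ denote the global residue of $H$ with respect to them. Then $\mathrm{Res}_G(H)=\theta^n\langle H\rangle$.

For a polynomial $H$, the formula of Aizenberg and Tsikh [9, (2.3)] reads
$$\langle H\rangle=\sum_{k\in\mathbb N^n,\ |k|\le\deg H}(-1)^{|k|}\ \bigl[x_1^{d(k_1+1)-1}\cdots x_n^{d(k_n+1)-1}\bigr]\ H\,q_1^{k_1}\cdots q_n^{k_n}. \tag{2.1}$$
Let $C$ be a polynomial acting on $V$ by multiplication, and write $\det(1-yC)=\sum_{j=0}^N\chi_jy^j$. As in [9, §5], Newton's identities and the trace formula give
$$\chi_j=[y^j]\ \sum_{i=0}^N\frac1{i!}\Bigl(-\sum_{m=1}^N\langle C^mJ\rangle\,\frac{y^m}m\Bigr)^i . \tag{2.2}$$
If $C$ is invertible in $V$, then Cayley–Hamilton yields
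$$\Bigl\langle\frac HC\Bigr\rangle=-\frac1{\chi_N}\sum_{j=0}^{N-1}\chi_j\,\langle HC^{N-1-j}\rangle . \tag{2.3}$$

The monomials $x^a$ with all $a_i<d$ form a basis modulo the $x_i^d+q_i$ over any coefficient ring. Hence $\langle H\rangle$ and the $\chi_j$ are universal polynomials over $\mathbb Z$ in the coefficients of $H$, $C$ and $q$. The identity that defines the residue is preserved under specialization. So (2.1) and (2.3) hold in every characteristic. In positive characteristic, (2.2) is evaluated on lifts to characteristic zero and then reduced.

It remains to extract Laurent coefficients.

**(2.4) Lemma.** *Let $X$ and $Y$ be polynomials in $\theta$ over a domain. Write $Y=Y_0\theta^m-Y_1$, where $Y_0\ne0$ is the leading coefficient and $\deg Y_1<m$. For $b\ge\max(0,\deg X-j)$, the coefficient of $\theta^j$ in the expansion of $X/Y$ at infinity is*
$$\frac1{Y_0^{\,b+1}}\ \bigl[\theta^{\,j+m(b+1)}\bigr]\ X\sum_{i=0}^bY_1^i\,(Y_0\theta^m)^{b-i}.$$

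**Proof:** We have $X/Y=\sum_iXY_1^i/(Y_0\theta^m)^{i+1}$. The $i$-th term has degree at most $\deg X-i-m$, so the terms with $i>b$ do not contribute. $\diamond$

**(2.5) Algorithm.**

**Input:** Any polynomials $g_1,\dots,g_n,h\in K[x]$.
**Output:** The sum $\mathrm{Res}_g(h)$ of the residues at the isolated zeros.

**Step 1:** If all the $g_i$ are zero, return $0$. Otherwise choose $d$ and adjoin $c_1,\dots,c_n$ as in (1.1).

**Step 2:** Put $C=(\zeta-\ell)\prod_i(1-u_ix_i)$. Compute $\theta^n\langle1/C\rangle$ by (2.1)–(2.3), and extract the coefficient of $\theta^1$ by (2.4). The result is $\psi$, written as a quotient $\psi_1(\zeta)/\psi_0(\zeta)$.

**Step 3:** Put $C'=(\zeta-v\ell)\,\psi_0(\ell)-\psi_1(\ell)$. Compute $\theta^n\langle h\,\psi_0(\ell)/C'\rangle$ in the same way, and extract the coefficient of $\theta^0$.

**Step 4:** Apply (2.4), with $\zeta$ in place of $\theta$, to extract the coefficient of $\zeta^{-1}$. Return this coefficient.

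**Proof of correctness:** The denominator $\psi_0$ is a power of the leading $\theta$-coefficient of $\pm\det C$. Up to a factor free of $\zeta$, this determinant equals $\prod_\xi(\zeta-\ell(\xi))$, where the product runs over all roots with multiplicity. After scaling to valuation zero, a factor reduces to $\zeta-\ell(p)$ if $\xi$ has limit $p$, and to a nonzero constant otherwise. So the roots of $\psi_0$ are among the values $\ell(p)$.

By the proof of (1.9), $\psi_0(\ell)$ is invertible in $V$. Hence so is $C'=\psi_0(\ell)(\zeta-L)$. Steps 3 and 4 therefore evaluate the formula in (1.9). $\diamond$

When $Z(g)$ is known to be finite, Step 2 can be omitted and $\theta^n\langle h/(\zeta-\ell)\rangle$ used in Step 3.

## 3. Residues in the Counting Hierarchy

The counting hierarchy $\mathsf{CH}$ is the union of the classes $\mathsf P,\ \mathsf{PP},\ \mathsf{PP}^{\mathsf{PP}},\dots$. It lies in $\mathsf{PSPACE}$. It is closed under quantification over strings of polynomial length, and it equals $\mathsf P$ if $\mathsf P=\mathsf{PP}$.

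The general algorithms in [12],[13] rest on linear algebra of exponential size, which gives the bound $\mathsf{PSPACE}$. Andrews, Garg and Schost [4], building on [5], recently placed the resultant and the Nullstellensatz in $\mathsf{CH}$. Meiburg [20] used (2.1) and (2.2) for a similar purpose, for traces modulo pure powers. We follow their method of evaluation. Algorithm (2.5) supplies the formula to be evaluated.

Let $K_0$ be $\mathbb Q$ or a finite prime field, whose order is part of the input. Let $K=K_0(z_1,\dots,z_s)$. Input polynomials lie in $\mathbb Z[z,x]$ and are given by division-free circuits with constants $\pm1$. This includes the dense and the sparse encodings.

A family of integer polynomials indexed by binary strings $\omega$ is called *accessible* if three conditions hold:

- The number of variables is polynomial in $|\omega|$.
- The degrees, and the bit lengths of the coefficients, are at most $2^{|\omega|^{O(1)}}$.
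- The sign and any specified bit of any specified coefficient can be decided in $\mathsf{CH}$.

The following facts are standard.

**(3.1) Lemma.** *Polynomials given by circuits are accessible. Accessibility is preserved by:*

*(i) sums and products over an index of polynomial length;*

*(ii) quotients and remainders of the coefficients by accessible integers;*

*(iii) taking a coefficient, or the leading coefficient, with respect to some of the variables;*

*(iv) differentiation, and substitution of an accessible polynomial for a variable.*

**Proof:** For integers, the first claim is the theorem of [2] that the bits of a circuit value are in $\mathsf{CH}$. Claims (i) and (ii) for integers follow from the uniform constant-depth threshold circuits for iterated sums, iterated products and division [18]; see [6].

For polynomials, substitute $2^{bD^{j-1}}$ for the $j$-th variable. Here $D$ exceeds all degrees involved, and $b$ exceeds all bit lengths involved. This is a ring homomorphism, and its values have exponential bit length. After adding a suitable constant to account for signs, the coefficients appear as blocks of bits. This proves the first claim and (i).

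In (iii), a leading coefficient is located by quantifying over exponent vectors. Part (iv) follows from (i) and (iii). $\diamond$

**(3.2) Theorem.** *There are accessible polynomials $X,Y\in\mathbb Z[z]$, depending on the input $(g_1,\dots,g_n,h)$, such that $Y\neq0$ in $K$ and*
$$\mathrm{Res}_g(h)=X/Y .$$
*No hypothesis on $g$ is required. In particular, the vanishing of $\mathrm{Res}_g(h)$ is decidable in $\mathsf{CH}$. For $K=\mathbb Q$, so are its sign and any specified binary digit.*

**Proof:** The size of the circuits gives a degree bound $d$ of polynomial bit length. Then $N=d^n$ also has polynomial bit length. The variables that occur are $x,z,u,v,c,\theta,\zeta,y$, so there are polynomially many of them.

The Jacobian is a sum of $n!$ products. Each of (2.1)–(2.4) is a fixed composition of the operations in (3.1), with indices of polynomial length. In (2.2) we multiply by $(N!)^{N+1}$ and divide exactly at the end. Over a finite field, we reduce the coefficients before selecting a leading coefficient.

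Algorithm (2.5) uses these formulas a fixed number of times. It therefore returns a quotient of two accessible polynomials in $z,u,v,c$. This quotient does not depend on $u,v,c$. Take the lexicographically largest monomial in $u,v,c$ that occurs in the denominator. Its coefficients in the numerator and the denominator are the required $X$ and $Y$. The last assertions follow from (3.1). $\diamond$

We have not tried to minimize the level of the hierarchy, and we make no claim about practical running times.

## 4. Ideal Membership and Normal Forms

Membership in the radical of an ideal [4] and in its integral closure [1] are known to lie in $\mathsf{CH}$. For membership in a complete intersection ideal itself, the best bound we know of is $\mathsf{PSPACE}$ [12],[13].

**(4.1) Theorem.** *Let $g_1,\dots,g_r,h\in K_0[x_1,\dots,x_n]$, with $r\le n$, and let $I=\langle g_1,\dots,g_r\rangle$. One can decide in $\mathsf{CH}$ whether $h$ lies in all primary components of $I$ that belong to minimal primes of codimension $r$. In particular, membership in complete intersection ideals is in $\mathsf{CH}$.*

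**Proof:** For $r<j\le n$, put $g_j=z_{j0}-\sum_kz_{jk}x_k$ with indeterminate coefficients. Let $K_1=K_0(z_{jk}:k\ge1)$ and $K=K_1(z_{j0}:r<j\le n)$. Then $K[x]/\langle g_1,\dots,g_n\rangle$ is the localization of $K_1[x]/I$ at the nonzero polynomials in the $n-r$ linear forms $\sum_kz_{jk}x_k$.

Every minimal prime $\mathfrak p$ of $I$ has dimension at least $n-r$. It remains prime over $K_1$, and the generic linear forms are algebraically independent modulo it. So it survives the localization, and its dimension drops by $n-r$.

The zero-dimensional components of the enlarged system therefore correspond to the minimal primes of codimension $r$. Their local rings are $(K_1[x]/I)_{\mathfrak p}$, which are faithfully flat over $(K_0[x]/I)_{\mathfrak p}$. We must decide whether $h$ vanishes in the product $A$ of these rings.

By (1.7)(i) we have $\dim_KA\le N$, so the monomials of degree less than $N$ span $A$. By duality, $h=0$ in $A$ if and only if
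$$\mathrm{Res}_g(hx^a)=0\qquad\text{for all } |a|<N .$$
This condition is in $\mathsf{CH}$ by (3.2). The last assertion holds because complete intersections are unmixed. $\diamond$

The next result shows how far (4.1) can be improved or extended. We use two known theorems. The permanent is $\#\mathsf P$-hard [28], and membership in homogeneous ideals over $\mathbb Q$ is $\mathsf{PSPACE}$-hard [19].

**(4.2) Proposition.** *Let $K_0=\mathbb Q$.*

*(i) Membership in complete intersection ideals is in $\mathsf P$ if and only if $\mathsf P=\mathsf{PP}$.*

*(ii) Membership in zero-dimensional homogeneous ideals with one more generator than variables is $\mathsf{PSPACE}$-hard.*

*(iii) It is $\mathsf{PSPACE}$-hard to decide whether the normal form of a polynomial, modulo a zero-dimensional homogeneous complete intersection, is divisible by the last variable. Here the term order is graded reverse lexicographic.*

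**Proof:** (i) One direction follows from (4.1). For the other, suppose that membership is in $\mathsf P$. A polynomial lies in $\langle x_1^2-x_1,\dots,x_n^2-x_n\rangle$ exactly when it vanishes on $\{0,1\}^n$. Hence $\mathsf P=\mathsf{NP}$. Next, the polynomial
$$\prod_i\sum_ja_{ij}x_j-b\,x_1\cdots x_n$$
lies in $\langle x_1^2,\dots,x_n^2\rangle$ exactly when $b$ is the permanent of $(a_{ij})$. So the permanent can be guessed and verified. It is therefore computable in polynomial time, and $\mathsf P=\mathsf{PP}$.

(ii) Let $\mathfrak a$ be generated by forms $a_1,\dots,a_m$, and let $D\ge\deg h$. Choose $b>\max\deg a_j$, and put $k_j=b-\deg a_j$. With new variables $y_j$, set
$$\mathfrak c=\langle x_1^{D+1},\dots,x_n^{D+1},\,y_1^{k_1+1},\dots,y_m^{k_m+1}\rangle,\qquad U=\sum_jy_j^{k_j}a_j,\qquad M=\prod_jy_j^{k_j}.$$
We claim that $h\in\mathfrak a$ if and only if $hM\in\mathfrak c+\langle U\rangle$.

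Modulo $\mathfrak c$ we have $U\cdot(M/y_j^{k_j})\equiv a_jM$, which proves one direction. For the other, take the coefficient of $M$ in a representation of $hM$. This gives $h\in\mathfrak a+\langle x_1^{D+1},\dots,x_n^{D+1}\rangle$. That ideal is homogeneous and agrees with $\mathfrak a$ up to degree $D$, so $h\in\mathfrak a$.

(iii) Add a last variable $t$, and let $\mathfrak c'=\mathfrak c+\langle U-t^b\rangle$. This is a zero-dimensional homogeneous complete intersection. By [14, Proposition 15.12],
$$\mathrm{in}(\mathfrak c'+\langle t\rangle)=\mathrm{in}(\mathfrak c')+\langle t\rangle .$$
So setting $t=0$ in the normal form of $hM$ modulo $\mathfrak c'$ gives its normal form modulo $\mathfrak c+\langle U,t\rangle$. By the claim in (ii), the latter is zero if and only if $h\in\mathfrak a$. $\diamond$

Thus, unless $\mathsf{CH}=\mathsf{PSPACE}$, Theorem (4.1) does not extend to $n+1$ equations. Under the same assumption, the coefficients of Gröbner normal forms do not satisfy the bound (3.2), even for flat systems.

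## 5. An Example

Consider the system
$$g_1=x_1^2-x_1,\qquad g_2=x_1x_2 .$$
Its zero set consists of the line $x_1=0$ and the isolated point $(1,0)$. The initial forms have the common factor $x_1$ for all weights, so (0.3) does not apply. We take $f=(1,x_2^2)$, which has no zeros. Then
$$G_1=x_1^2-x_1+\tau,\qquad G_2=x_1x_2+\tau x_2^2$$
is flat for $w=(1,1)$.

The four roots of $G$ are $(\alpha,0)$ and $(\alpha,-\alpha/\tau)$, where $\alpha^2-\alpha+\tau=0$. One root tends to $(1,0)$, and one escapes to infinity. The other two tend to the points $(0,0)$ and $(0,-1)$ on the line.

We use $\eta=1$, and we display the formulas at $u=(1,1)$, where $\ell$ still separates the three limit points. With
$$S=\tau\zeta^2+(1-\tau)\zeta+(1-\tau)^2,$$
the integral (1.3) gives
$$\Phi_1=\frac1{\zeta(\zeta^2-\zeta+\tau)}-\frac{(1-\tau)^2}{\tau\zeta S},\qquad \Phi_{x_2}=-\frac{1-\tau}{\tau S}.$$
The coefficient of $\tau^{-1}$ in $\Phi_1$ is
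$$\psi=-\frac1{\zeta(\zeta+1)} .$$
Its poles $0$ and $-1$ are the values of $\ell$ at the two spurious limit points, as predicted by (1.7).

Now let $h=1+x_2$. The coefficient of $\tau^0$ in $\Phi_h=\Phi_1+\Phi_{x_2}$ is
$$\phi_{h,0}=1+\frac1{\zeta-1}-\frac1\zeta-\frac1{\zeta^2}-\frac1{\zeta+1}.$$
The polynomial part $1$ comes from the escaping root. Discarding the poles of $\psi$ leaves only $\zeta=1$, so (1.8)(iii) gives $\mathrm{Res}_g(h)=1$. This agrees with the value of $h$ at $(1,0)$ divided by the Jacobian there.

Both corrections are needed. The residue of the deformed system is $\mathrm{Res}_G(h)=0$, by (0.3). Removing only the escaping root gives $\operatorname{Tres}\phi_{h,0}=-1$.
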